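\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.0in]{geometry}

\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\renewcommand\P{{\mathbf P}}
\newcommand\E{{\mathbf E}}
\newcommand\one{{\mathbf 1}}
\newcommand\ii{{\mathrm i}}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}
\newcommand\tr{\operatorname{trace}}
\newcommand\gap{\operatorname{gap}}
\newcommand\eps{\varepsilon}
\newcommand\CA{{\mathcal A}}
\newcommand\CL{{\mathcal L}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The threshold for the local semi-circle law]{The threshold for the local semi-circle law, largest gaps and random eigenvectors}
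\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the bulk of the spectrum of a Wigner matrix whose entries have a finite variance, and possibly no higher moment. We prove the following.
\begin{itemize}
\item The threshold scale for the local semi-circle law is $\sqrt{\log n}/n$. This solves a problem of Vu and Wang.
\item The largest gap between eigenvalues is asymptotic to an explicit multiple of $\sqrt{\log n}/n$, in both the real and the complex case.
\item All unit eigenvectors in the bulk have infinity norm $O(\sqrt{\log n/n})$.
\end{itemize}
For matrices with concentrated columns, such as random $\pm1$ matrices, we also prove a local law with gaussian tails at every energy and every scale.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The local semi-circle law}

Let $M_n=(\xi_{ij})$ be a random $n\times n$ Hermitian matrix and put $W_n:=M_n/\sqrt n$. We write $N_I$ for the number of eigenvalues of $W_n$ in an interval $I$, and $\rho(x):=\frac1{2\pi}\sqrt{(4-x^2)_+}$ for the semi-circle density. A local semi-circle law (LSCL) asserts that
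\begin{equation}\label{LSCL}
\Big|N_I-n\int_I\rho(x)\,dx\Big|\le\delta n|I|
\end{equation}
for short intervals $I$. In the terminology of Vu and Wang \cite{VW}, the LSCL \emph{holds at scale} $f(n)$ if, for each fixed $\delta>0$, with probability $1-o(1)$ all bulk intervals of length $\omega(f(n))$ satisfy \eqref{LSCL} simultaneously. Such a scale is a \emph{threshold} if the LSCL holds at no scale $o(f(n))$.

Following \cite{VW}, call a random vector $X$ \emph{$K$-concentrated} if every convex $1$-Lipschitz function of $X$ deviates from its median by $u$ with probability at most $C\exp(-cu^2/K^2)$. Independent coordinates bounded by $K$ give an example.

\begin{theorem}[Vu and Wang \cite{VW}]\label{thm:VW}
Suppose that the upper triangular entries of $M_n$ are independent with mean $0$ and variance $1$, and that the rows, with their diagonal entries deleted, are $K$-concentrated. Then the LSCL holds at scale $K^2\log n/n$.
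\end{theorem}

Vu and Wang asked for the threshold, which they did not expect to lie below
$$h_n:=\frac{\sqrt{\log n}}n .$$
We show that $h_n$ is the answer, and that concentration is not needed.

{\bf Notation.} Asymptotic notation refers to $n\to\infty$, and $n$ is always assumed large. The letters $C,c$ denote positive constants which may change from line to line. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(n^{-D})$ for every fixed $D$. We write $\|A\|$ and $\|A\|_F$ for the spectral and Frobenius norms. A \emph{bulk interval} is a fixed compact interval $J\subset(-2,2)$ of positive length. A statement proved for all bulk intervals is applied without comment to slightly larger ones.

\subsection{The threshold}

\begin{definition}\label{def}
We call $M_n$ a \emph{Wigner matrix} if the $\xi_{ij}$, $i\le j$, are independent with mean $0$, the diagonal entries have bounded variance, the other entries have variance $1$, and
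\begin{equation}\label{UI}
\lim_{L\to\infty}\ \sup_{n,\ i<j}\E|\xi_{ij}|^2\one_{|\xi_{ij}|>L}=0 .
\end{equation}
We assume that either all entries are real, and then put $\beta=1$, or $\sup_{n,\,i<j}|\E\xi_{ij}^2|<1$, and then put $\beta=2$.
\end{definition}

If the entries above the diagonal are copies of one random variable, then \eqref{UI} is automatic. The only moment assumption is then the finite variance of Wigner's global law.

\begin{theorem}[Threshold for the LSCL]\label{thm:main}
Let $M_n$ be a Wigner matrix and $J$ a bulk interval.
\begin{itemize}
\item[(i)] For any $\delta,D>0$ there is $C>0$ such that, with probability at least $1-n^{-D}$, \eqref{LSCL} holds for all intervals $I\subset J$ with $|I|\ge Ch_n$.
\item[(ii)] For any $C>0$ there is $\delta>0$ such that, with probability $1-o(1)$, \eqref{LSCL} fails for some interval $I\subset J$ with $|I|\ge Ch_n$.
\end{itemize}
In particular, the threshold scale exists and equals $\sqrt{\log n}/n$.
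\end{theorem}

\begin{remark}
One cannot weaken \eqref{UI} to Lindeberg's condition, which suffices for the global law. Let $d=\log\log n$, and let the entries be $\pm\sqrt{n/d}$ with probability $d/2n$ each and $0$ otherwise. Then about $n/\log n$ rows vanish, so $0$ is an eigenvalue of very large multiplicity.
\end{remark}

\subsection{The largest gap}

Let $\gap_J(W_n)$ be the largest length of a subinterval of $J$ containing no eigenvalue of $W_n$. Ben Arous and Bourgade \cite{BB} found its asymptotics for the GUE, and Vu and Wang conjectured that the order $h_n$ persists for random $\pm1$ matrices. We prove this with the exact constant.

\begin{theorem}[Largest gap]\label{thm:gap}
Let $M_n$ be a Wigner matrix and $J$ a bulk interval. Then, in probability,
\begin{equation}\label{gaplimit}
\frac{\gap_J(W_n)}{h_n}\longrightarrow\frac{8}{\sqrt\beta\,\min_{x\in J}\sqrt{4-x^2}} .
\end{equation}
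\end{theorem}

\subsection{Norm of random eigenvectors}

Under the hypotheses of Theorem \ref{thm:VW}, the bound $O(K\sqrt{\log n/n})$ on the entries of bulk eigenvectors was obtained in \cite{VW}. Here too concentration can be dropped. The order of the bound is optimal, as the gaussian ensembles show.

\begin{theorem}[Infinity norm of eigenvectors]\label{thm:vec}
Let $M_n$ be a Wigner matrix and $J$ a bulk interval. For any $D>0$ there is $C>0$ such that, with probability at least $1-n^{-D}$, every unit eigenvector $u$ of $W_n$ with eigenvalue in $J$ satisfies $\|u\|_\infty\le C\sqrt{\log n/n}$.
\end{theorem}

\subsection{Gaussian tails at all scales}

When concentration is available one can say more. For $z$ in the upper half plane $\C^+$, let
$$s(z):=\frac1n\tr(W_n-z)^{-1},\qquad m(z):=\int\frac{\rho(x)\,dx}{x-z}.$$
The next theorem has no restriction on the energy or the scale, and $K$ may depend on $n$.

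\begin{theorem}[Local law with gaussian tails]\label{thm:tail}
Let $K\ge1$. Suppose that the vectors $X_j:=(\xi_{1,j+1},\dots,\xi_{j,j+1})$, $1\le j<n$, and the diagonal entries are jointly independent, centered and $K$-concentrated, and that $\E X_jX_j^*$ is the identity. Then for all $z\in\C^+$ and all $u\ge CK^2$,
\begin{equation}\label{tail1}
\P\Big(|s(z)-m(z)|\ge\frac u{n\Im z}\Big)\le C\exp(-cu^2/K^2).
\end{equation}
Moreover, for $0<\delta<1$ and any bounded interval $I\subset\R$ with $n|I|\ge CK^2/\delta^2$,
\begin{equation}\label{tail2}
\P\big(\text{\eqref{LSCL} fails}\big)\le C\exp(-c\,\delta^4n^2|I|^2/K^2).
\end{equation}
Here $C,c$ depend only on the constants in the definition of $K$-concentration.
\end{theorem}

By a union bound, the scale $K^2\log n/n$ of Theorem \ref{thm:VW} improves to $(K\sqrt{\log n}+K^2)/n$ for these matrices, edges included. Concentration enters only through a Hanson--Wright inequality. By \cite{RV}, the theorem therefore also holds, with $K=O(1)$, for real Wigner matrices with uniformly sub-gaussian entries.

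\subsection{Comparison to earlier results}

For a single interval, the LSCL is known down to length $\omega(1/n)$ for sub-gaussian entries \cite{ESY,CMS}. The tail bounds there are too weak for a union bound at scale $h_n$. The optimal rigidity theorem of Bourgade, Lopatto and Zeitouni \cite{BLZ} gives the scale $\log n/n$ for sub-exponential entries. G\"otze, Naumov and Tikhomirov \cite{GNT} reach logarithmic scales with four moments, and Aggarwal \cite{Ag} proves a local law at scale $n^{-1+o(1)}$ with $2+\eps$ moments. Gaussian tails of the type \eqref{tail1} were obtained for $\beta$-ensembles, hence for the GOE and GUE, by Bourgade, Mody and Pain \cite{BMP}; see also \cite[Appendix C]{HK}. These two arguments use the explicit structure of the ensembles.

The GUE result of \cite{BB} was refined by Feng and Wei \cite{FW}. It was extended to complex Wigner matrices by Bourgade \cite{Bo} and by Landon, Lopatto and Marcinek \cite{LLM}, under high moment assumptions. The paper \cite{LLM} also reduces the real case to the GOE, and lists the GOE constant as an open problem. To our knowledge Theorem \ref{thm:gap} is new even for the GOE. Its constant agrees with the hole probability of the $\mathrm{Sine}_\beta$ process computed by Valk\'o and Vir\'ag \cite{VV}.

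For sub-exponential entries, Benigni and Lopatto \cite{BL} proved the bound of Theorem \ref{thm:vec} throughout the spectrum, and Osman \cite{Os} recently obtained Gumbel laws for the largest entry. With four moments the optimal order is known with a weaker probability bound \cite{GNT}. The new point in Theorem \ref{thm:vec} is that two moments suffice in the bulk.

We use several known ideas. Conditioning on the positions of large entries appears in \cite{Ag}. For the method of characteristics see \cite{HL,SW}. Changes of variables in the eigenvalue density go back at least to \cite{Jo}. The replacement of entries follows \cite{TV}, combined with a smoothed maximum as in \cite{LLM}. We do not determine the best relation between $C$ and $\delta$ in Theorem \ref{thm:main}, nor the fluctuations in Theorem \ref{thm:gap}.

\vskip2mm
{\it Structure of the paper.} Section \ref{sec:proj} contains a weighted projection lemma for heavy tailed entries. In Section \ref{sec:st} we deduce a local law at a polylogarithmic scale. Section \ref{sec:gauss} treats matrices with a small gaussian component, and Section \ref{sec:comp} removes this component and proves Theorems \ref{thm:main} and \ref{thm:gap}. Theorem \ref{thm:vec} is proved in Section \ref{sec:vec}, and Theorem \ref{thm:tail} in the appendix.

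\section{A one-sided weighted projection lemma}\label{sec:proj}

Call $W_n=M_n/\sqrt n$ \emph{admissible} if $M_n$ satisfies Definition \ref{def}, except that the off-diagonal variances are only required to be $1+o(1)$, uniformly. The estimates in this section and the next are uniform over any family for which these assumptions hold uniformly.

Under \eqref{UI} a weighted projection need not be concentrated, but its lower tail is still exponentially small.

\begin{lemma}[Weighted projections from below]\label{lem:proj}
There are $C,c>0$ with the following property. Let $N,p\le n$, and let $Y$ be an $N\times p$ matrix with independent entries, each distributed as some off-diagonal entry of $M_n$. Let $0\preceq B\preceq \mathrm{Id}$ be a deterministic $N\times N$ matrix with $r:=\tr B\ge Cp\log n$. Then
$$\P\Big(Y^*BY\succeq\frac r{64}\mathrm{Id}\Big)\ge1-e^{-cr}.$$
\end{lemma}

\begin{proof}
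By \eqref{UI} there is a constant $L$ such that each entry is \emph{small}, meaning at most $L$ in modulus, with probability at least $3/4$, and has variance at least $1/2$ given that it is small. Since $0\le B_{jj}\le1$, Chernoff's bound shows that with probability at least $1-pe^{-cr}$,
$$\sum_jB_{jj}\one\{Y_{ja}\text{ is small}\}\ge r/2\qquad\text{for all }a\le p.$$
Condition on a set of small positions with this property, and on the values of all other entries. Write $Y=Y_0+\tilde Y$, where $Y_0$ is the conditional mean. The entries of $\tilde Y$ are independent, centered and bounded by $2L$.

Let $\Pi$ project onto the orthogonal complement of the range of $B^{1/2}Y_0$, and put $B':=B^{1/2}\Pi B^{1/2}$. Then $0\preceq B'\preceq B$ and $\tr(B-B')\le p$. For a unit vector $u\in\C^p$,
$$\|B^{1/2}Yu\|\ge F_u:=\|\Pi B^{1/2}\tilde Yu\|,\qquad
\E F_u^2=\sum_{j,a}B'_{jj}|u_a|^2\,\E|\tilde Y_{ja}|^2\ge\frac12\Big(\frac r2-p\Big)\ge\frac r8 .$$
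The function $F_u$ is convex and $1$-Lipschitz in $\tilde Y$. Talagrand's inequality \cite[Chapter 4]{Le} gives $\P(|F_u-(\E F_u^2)^{1/2}|\ge x)\le Ce^{-cx^2/L^2}$, so $\P(F_u\le\sqrt r/4)\le Ce^{-cr}$. Take a union bound over a $(16Ln)^{-1}$-net of the unit sphere with at most $(CLn)^{2p}$ points. As $\|\tilde Y\|\le2Ln$, we get $F_u\ge\sqrt r/8$ for all unit $u$.
\end{proof}

\section{Random matrices and the Stieltjes transform}\label{sec:st}

We write $G(z)$ for the resolvent of the matrix under discussion, $s=\frac1n\tr G$, and $\eta=\Im z$. Recall that $m^2+zm+1=0$, that $|m|\le1$, and that $m$ extends continuously to $[-2,2]$ with $m(E)=-E/2+\ii\pi\rho(E)$. We often use the identity $\sum_j|G_{ij}|^2=\Im G_{ii}/\eta$. By interlacing, a perturbation of rank $k$, or the removal of $k$ rows and columns, changes $\tr f(W_n)$ by at most $k\|f'\|_{L^1}$ when $f$ vanishes at infinity.

The following is a form of Pleijel's classical inequality.

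\begin{lemma}\label{lem:pl}
Let $I$ have endpoints $a<b$, let $\eta>0$, and put $\Delta(x):=|s-m|(x+\ii\eta)$. Then
$$\Big|\frac{N_I}n-\int_I\rho\Big|\le\int_I\Delta(x)\,dx+C\eta\,\big(1+\Delta(a)+\Delta(b)\big).$$
\end{lemma}

\begin{proof}
Integrate the Poisson kernel over $I$ and use $\arctan x=\frac\pi2\operatorname{sgn}x-\frac x{1+x^2}+O(\frac1{1+x^2})$. This gives
$$\frac{N_I}n=\frac1\pi\int_I\Im s(x+\ii\eta)\,dx+O\big(\eta|s(a+\ii\eta)|+\eta|s(b+\ii\eta)|\big).$$
Subtract the same formula for $\rho$ and $m$.
\end{proof}

Set $\eta_*:=\log^4n/n$.

\begin{proposition}[Polylogarithmic scale]\label{prop:meso}
Let $W_n$ be admissible and fix $\eps,\theta>0$. W.o.p., for all $z$ with $|\Re z|\le2-\eps$ and $\eta_*\le\eta\le1$,
$$|s(z)-m(z)|\le\theta,\qquad\max_{i,j}|G_{ij}(z)|\le C(\eps).$$
\end{proposition}

By a diagonal argument, $\theta$ can be replaced by some deterministic $o(1)$.

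\begin{proof}
Let $2c_0$ be the minimum of $\Im m$ over $|\Re z|\le2-\eps$, $0\le\eta\le1$. Then $0<c_0<1/3$, and we may assume $\theta<c_0/2$. Fix $z$ and put $p:=\lceil\log^2n\rceil$.

{\it Step 1: bounding the resolvent.} For a set $S$ of at most $p$ indices, let $G^S$ be the resolvent of the minor with $S$ removed, and $s^S:=\frac1n\tr G^S=s+o(1)$. Let $Y$ be the $S^c\times S$ block of $M_n$. By Schur's formula,
\begin{equation}\label{schur}
G_{SS}=-Z^{-1},\qquad Z:=z-(W_n)_{SS}+\tfrac1nY^*G^SY,\qquad\Im Z\succeq\tfrac1nY^*(\Im G^S)Y .
\end{equation}
Condition on the minor and apply Lemma \ref{lem:proj} to $B=\eta\Im G^S$, whose trace is $n\eta\Im s^S$. We find that w.o.p.
\begin{equation}\label{step1}
\Im s\ge c_0\quad\Longrightarrow\quad\Im Z\succeq c_0/128\ \text{ and }\ \|G_{SS}\|\le128/c_0 .
\end{equation}
Apply the same argument to the minor, with one more index removed. It shows that w.o.p. $\Im s\ge c_0$ also implies
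\begin{equation}\label{minor}
\max_j|G^S_{jj}|\le128/c_0 .
\end{equation}

{\it Step 2: the self-consistent equation.} Let $|S|=p$ and condition on a minor satisfying \eqref{minor}. Write $Z=z+s^S+Z_1+Z_2$, where $Z_1$ is diagonal with entries $\frac1n\sum_j(|Y_{ja}|^2-1)G^S_{jj}$. These entries are $o(1)$ in $L^1$, by \eqref{UI}, \eqref{minor} and truncation. Each entry of $Z_2$ has second moment $O(n^{-1}+n^{-2}\|G^S\|_F^2)=O(1/n\eta)$. With $\|\cdot\|_1$ the trace norm, it follows that
$$\E\,p^{-1}\|Z_1+Z_2\|_1\le o(1)+p^{-1/2}\E\|Z_2\|_F\le o(1)+C\sqrt{p/n\eta}=o(1).$$
Fix a small $\tau>0$ and let $\psi:=\frac1p\tr(Z+\ii\tau)^{-1}$. Since $\|(Z+\ii\tau)^{-1}\|\le1/\tau$, the resolvent identity gives $\E\psi=(z+s^S+\ii\tau)^{-1}+o(1)$.

Divide the remaining random variables into $p$ independent groups. The group of $a\in S$ consists of column $a$ of $Y$ and the $\xi_{ba}$ with $b\in S$, $b\le a$. Changing one group changes $Z$ by a matrix of rank at most $2$, and hence changes $\psi$ by at most $4/p\tau$. By the bounded differences inequality, $|\psi-\E\psi|\le\tau$ except with probability $4e^{-cp\tau^4}$. Together with \eqref{step1}, this shows that w.o.p. $\Im s\ge c_0$ implies
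$$\frac1p\tr G_{SS}=-\frac1{z+s}+O(\tau).$$
Average over the $n$ cyclic intervals $S$ of length $p$. The left side becomes $s$, so
$$\frac{(s-m)(s+z+m)}{s+z}=s+\frac1{z+s}=O(\tau).$$
Since $|s+z+m|\ge\max(c_0,|s+z|-1)$, we get $s-m=O(\tau)$. For $\tau$ small we conclude that w.o.p.
\begin{equation}\label{step2}
\Im s(z)\ge c_0\quad\Longrightarrow\quad|s(z)-m(z)|\le\theta/2 .
\end{equation}

{\it Step 3: continuity.} We have $\E\frac1n\tr W_n^2=1+o(1)$, so Jensen's inequality gives $\E\Im s(\ii)\ge\frac12-o(1)$. By interlacing and bounded differences, $\Im s(\ii)\ge1/3$ w.o.p. Take a grid of mesh $n^{-3}$ in our domain, containing $\ii$. W.o.p., \eqref{step2} and \eqref{step1} for $|S|\le2$ hold at all its points. The functions $s,m,G_{ij}$ are $n^2$-Lipschitz. Hence the conclusion of \eqref{step2} at one grid point implies its hypothesis at the neighbouring points, and both claims propagate to the whole domain.
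\end{proof}

\section{Matrices with a small gaussian component}\label{sec:gauss}

In this section $s$, $N_I$ and the eigenvalues $\lambda_1<\dots<\lambda_n$ refer to
\begin{equation}\label{H}
H:=V+\sqrt t\,\Gamma,\qquad t:=n^{-9/10}.
\end{equation}
Here $V$ is admissible, and $\Gamma$ is an independent GOE ($\beta=1$) or GUE ($\beta=2$) matrix, with density proportional to $\exp(-\frac{\beta n}4\tr\Gamma^2)$. Note that $H$ is admissible. We fix a bulk interval $J$.

\subsection{The local law at scale $h_n$}

\begin{proposition}\label{prop:char}
There is an absolute constant $c>0$ with the following property. Fix $a>0$ and $0<\theta<\min_J\rho$. For each $E\in J$, with probability at least $1-n^{-c\theta^2a^2}$,
$$|s(x+\ii ah_n)-m(E)|\le\theta\qquad\text{whenever }|x-E|\le\log n/n .$$
\end{proposition}

\begin{proof}
Put $\eta:=ah_n$ and $t_0:=\log^5n/n$. Realize $H$ as $H_{t_0}$, where $H_0$ is distributed as $V+\sqrt{t-t_0}\,\Gamma$, and $H_u-H_0$ is an independent matrix Brownian motion distributed as $\sqrt u\,\Gamma$ at time $u$. Let $s_u$ and $G_u$ belong to $H_u$. Let $Q$ be the closed disc with center $E+t_0m(E)$ and radius $\theta t_0$. By Proposition \ref{prop:meso}, w.o.p. $|s_0-m(E)|\le\theta/8$ on $Q$.

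Given $z_0\in Q$, solve $\dot z_u=-s_u(z_u)$ up to time $t_0$, stopping if $y_u:=\Im z_u$ reaches $\eta/2$. By It\^o's formula,
$$d\,s_u(z_u)=\one_{\beta=1}\,n^{-2}\tr G_u(z_u)^3\,du-n^{-1}\tr\big(G_u(z_u)^2\,dH_u\big).$$
We have $\tr|G_u(z_u)|^k\le n\Im s_u(z_u)/y_u^{k-1}$ for $k\ge2$, and $dy_u=-\Im s_u(z_u)\,du$. So the total drift is at most $n^{-1}\int_{\eta/2}^\infty y^{-2}dy=o(1)$. The real and imaginary parts of the martingale have quadratic variation at most $2n^{-2}\int_{\eta/2}^\infty y^{-3}dy=4/(a^2\log n)$. By the exponential martingale inequality, $|s_u(z_u)-s_0(z_0)|\le\theta/8$ along the whole curve, except with probability $4n^{-c\theta^2a^2}$. After decreasing $c$, this holds simultaneously for all $z_0$ in an $\eta\log^{-10}n$-net of $Q$, which needs only $\log^{O(1)}n$ points.

For two such curves,
$$|s_u(z_u)-s_u(z_u')|\le\frac{|z_u-z_u'|}2\Big(\frac{\Im s_u(z_u)}{y_u}+\frac{\Im s_u(z'_u)}{y'_u}\Big).$$
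Hence $|z_u-z_u'|\sqrt{y_uy_u'}$ is nonincreasing, and distances grow by a factor at most $4t_0/\eta\le\log^5n$. Any curve starting in $Q$ therefore stays within $o(\eta)$ of a curve from the net for as long as $y_u\ge\eta$. During that time $|s_u(z_u)-m(E)|\le\theta/2$.

If a curve reaches height $\eta$, continue it from there with constant velocity $-m(E)$. Let $\Xi(z_0)$ be its position at time $t_0$. Heights decrease strictly, so $\Xi$ is continuous on $Q$. Also $|\Xi(z_0)-z_0+t_0m(E)|\le\theta t_0/2$. For $z=x+\ii\eta$ as in the statement, $z_0\mapsto z_0-\Xi(z_0)+z$ thus maps $Q$ into itself. By Brouwer's theorem some curve ends at $z$. It lies above height $\eta$ before time $t_0$, so it was never modified, and $|s_{t_0}(z)-m(E)|\le\theta/2$.
\end{proof}

We combine this with Lemma \ref{lem:pl} in two ways. Taking $a$ large and a union bound over $E$ gives the first statement below. Taking $a=\theta b$ with $\theta$ small gives the second.
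\begin{itemize}
\item[(L1)] The conclusion of Theorem \ref{thm:main}(i) holds for $H$.
\item[(L2)] For any fixed $b>0$ and any deterministic $I\subset J$ of length $bh_n$, we have $N_I/(n\int_I\rho)\to1$ in probability, uniformly in $I$.
\end{itemize}

\subsection{The force on an eigenvalue}

Let $u_i$ be the unit eigenvectors of $H$, and put
$$v_i:=u_i^*Vu_i,\qquad g_i:=\frac{\lambda_i-v_i}t=t^{-1/2}u_i^*\Gamma u_i .$$
By Weyl's integration formula, given $V$, the eigenvectors and ordered eigenvalues have joint density proportional to
\begin{equation}\label{density}
\prod_{i<j}|\lambda_i-\lambda_j|^\beta\exp\Big(-\frac{\beta n}{4t}\sum_i(\lambda_i^2-2\lambda_iv_i)\Big)
\end{equation}
with respect to Haar measure times Lebesgue measure.

Write $T[x,y]:=\frac{T(x)-T(y)}{x-y}$ and $T[x,x]:=T'(x)$. Let $T$ be increasing, and smooth with positive derivative away from at most one point. Let $T$ act on configurations by moving each eigenvalue, keeping $V$ and the $u_i$ fixed. A change of variables in \eqref{density} gives, for every event $\CA$,
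\begin{equation}\label{cov}
\P(T\CA)=\E\,\CL\one_{\CA},
\end{equation}
where, with $d_i:=T(\lambda_i)-\lambda_i$,
\begin{equation}\label{logL}
\log\CL=\frac\beta2\sum_{i,j}\log T[\lambda_i,\lambda_j]+\Big(1-\frac\beta2\Big)\sum_i\log T'(\lambda_i)-\frac{\beta n}2\sum_i\Big(g_i+\frac{d_i}{2t}\Big)d_i .
\end{equation}
In the corresponding formula for the GOE or GUE, $g_i$ is replaced by $\lambda_i$. We show that the two are close for every individual bulk eigenvalue.

\begin{lemma}\label{lem:force}
W.o.p., $g_i=\lambda_i+o(1)$ uniformly over $\lambda_i\in J$, and $|g_i|\le3t^{-1/2}$ for all $i$.
\end{lemma}

\begin{proof}
The second claim holds because $\|\Gamma\|\le3$ w.o.p. For the first, we compute local averages of the $g_i$, and then show that $g_i$ is nearly monotone in $i$. Put $w:=n^{-19/20}$.

Let $E\in J$ and $\nu:=\frac1{nw}\sum_i\delta_{(\lambda_i-E)/w}$. We work on the event of Proposition \ref{prop:meso}, with $\theta=o(1)$. By Lemma \ref{lem:pl}, $\nu$ converges vaguely to $\rho(E)\,dx$. Moreover,
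\begin{equation}\label{nu}
\int\frac{d\nu(x)}{x-\ii}=s(E+\ii w)=-\frac E2+\ii\pi\rho(E)+o(1).
\end{equation}
Taking imaginary parts, we see that the finite measures $d\nu/(1+x^2)$ converge weakly. All this is uniform in $E$.

Fix a smooth nonzero $\phi\ge0$ supported in $[-1,1]$. The continuous kernel
$$k(x,y):=\phi[x,y]+\frac{\phi(x)\,y}{1+y^2}+\frac{\phi(y)\,x}{1+x^2}$$
is $O((1+x^2)^{-1}(1+y^2)^{-1})$. Its integral over $[-R,R]^2$ is $2\int\phi(x)\log\frac{R+x}{R-x}\,dx$, which tends to $0$ as $R\to\infty$. Thus $\iint k\,d\nu\,d\nu=o(1)$, and \eqref{nu} gives
$$\iint\phi[x,y]\,d\nu\,d\nu=E\int\phi\,d\nu+o(1).$$
Similarly $\iint\phi[x,y]^2d\nu\,d\nu=O(1)$.

Apply \eqref{logL} to $T(x)=x\pm\epsilon w\,\phi((x-E)/w)$ with $\epsilon=1/\log n$. Writing $\phi_i:=\phi((\lambda_i-E)/w)$ and expanding the logarithms, we get
$$\log\CL=\pm\frac{\beta\epsilon(nw)^2}2\Big(\frac1{nw}\sum_i(E-g_i)\phi_i+o(1)\Big).$$
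Since $\E\CL=1$, w.o.p. $\log\CL\le\log^2n$ for both signs. As $\sum_i\phi_i\ge cnw$, we conclude that w.o.p.
\begin{equation}\label{avg}
\frac{\sum_ig_i\phi_i}{\sum_i\phi_i}=E+o(1)\qquad\text{for all }E\in J\cap w\mathbb Z .
\end{equation}

Next, exchanging $u_i$ and $u_j$ preserves Haar measure. It multiplies \eqref{density} by
$$\exp\Big(-\frac{\beta n}{2t}(\lambda_i-\lambda_j)(v_i-v_j)\Big),$$
so this factor has mean $1$. By Markov's inequality, w.o.p. $(\lambda_i-\lambda_j)(v_i-v_j)\ge-t\log^2n/n$ for all $i,j$. Consequently,
$$w\le\lambda_i-\lambda_j\le4w\quad\Longrightarrow\quad g_i-g_j\le\frac{4w}t+\frac{\log^2n}{nw}=o(1).$$
Given $\lambda_i\in J$, take a point of $w\mathbb Z$ on each side of it, at distance between $2w$ and $3w$. Up to $o(1)$, $g_i$ is at most the average \eqref{avg} at the left point, and at least the average at the right point.
\end{proof}

\subsection{The largest gap}

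\begin{proposition}\label{prop:gap}
The convergence \eqref{gaplimit} holds for $H$.
\end{proposition}

\begin{proof}
Fix $a>0$, and put $r:=ah_n$ and $\gamma(E):=\frac\beta4\pi^2a^2\rho(E)^2$. Then $\min_J\gamma=1$ exactly when $2a$ equals the limit in \eqref{gaplimit}. We open a hole of length $2r$ around $E\in J$ and compute the cost. Fix a small $\theta>0$, then a large $R$, and put $y:=Rr$ and $z:=E+\ii y$.

{\it Step 1: opening a hole.} In the coordinate $x=\lambda-E$, let $T_\tau$ be the flow of the vector field
$$b(x):=\frac1x-\frac x{x^2+y^2}=\frac{y^2}{x(x^2+y^2)} .$$
The quantity $x^2/2+x^4/4y^2$ increases at unit speed. Put $\tau_1:=\frac{r^2}2(1+\frac1{2R^2})$ and $T:=T_{\tau_1}$. Then $T$ maps $\R\setminus\{0\}$ bijectively onto $\{|x|>r\}$, and
\begin{equation}\label{move}
0<T'(x)=\frac{b(Tx)}{b(x)}\le1,\qquad|Tx-x|\le\min\big(r,\,r^2|b(x)|\big)\le\frac{2ry^2}{x^2+y^2}.
\end{equation}

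Call a configuration \emph{regular} if $|s(z)-m(E)|\le\theta/2$ and the conclusion of Lemma \ref{lem:force} holds in a neighbourhood of $J$. By Proposition \ref{prop:char}, this has probability $1-O(n^{-2})$ when $R$ is large. Suppose that either a configuration or its image under $T$ is regular. Put $x_i:=\lambda_i-E$, let $s_\tau$ be the Stieltjes transform at time $\tau$ of the flow, and let
$$B_\tau:=\frac1n\sum_ib(T_\tau x_i)=s_\tau(E)-\Re s_\tau(z).$$
No eigenvalue moves by more than $y/R$. Hence $|s_\tau(z)-m(E)|\le\theta$ for all $\tau\le\tau_1$ if $R$ is large.

We evaluate \eqref{logL}. From the formula for $b$,
\begin{align*}
\frac d{d\tau}\sum_{i,j}\log T_\tau[x_i,x_j]&=\sum_{i,j}b[T_\tau x_i,T_\tau x_j]=n^2\big(\Re(s_\tau(z)^2)-s_\tau(E)^2\big)\\
&=-n^2\big(B_\tau^2+2B_\tau\Re s_\tau(z)+(\Im s_\tau(z))^2\big).
\end{align*}
By \eqref{move}, $\sum_i|d_i|=O(Rnr^2)$. If $|x_i|\le1/\log n$, regularity and $r=o(t)$ give $g_i+d_i/2t=E+o(1)$. For the other indices, $|d_i|\le r^2y^2\log^3n$ and $g_i=O(t^{-1/2})$. The last sum in \eqref{logL} therefore equals $E\sum_id_i+o(nr^2)=En\int_0^{\tau_1}B_\tau\,d\tau+o(nr^2)$. Altogether,
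\begin{align*}
\log\CL={}&-\frac{\beta n^2}2\int_0^{\tau_1}\Big(B_\tau^2+(2\Re s_\tau(z)+E)B_\tau+(\Im s_\tau(z))^2\Big)d\tau\\
&+\Big(1-\frac\beta2\Big)\sum_i\log T'(x_i)+o(\log n).
\end{align*}
The integrand lies between $\pi^2\rho(E)^2-C\theta$ and $\pi^2\rho(E)^2+C\theta+2B_\tau^2$. Since $T'\le1$, we obtain
\begin{align}
\log\CL&\le(-\gamma(E)+C\theta)\log n,\label{Lup}\\
\log\CL&\ge(-\gamma(E)-C\theta)\log n-\beta n^2\int_0^{\tau_1}B_\tau^2\,d\tau-\sum_i|\log T'(x_i)|,\label{Llow}
\end{align}
where $C$ does not depend on $\theta$ or $R$.

{\it Step 2: the upper bound.} Suppose $\min_J\gamma>1$. Every regular configuration with no eigenvalue in $[E-r,E+r]$ is the image under $T$ of a configuration satisfying \eqref{Lup}. By \eqref{cov}, for $\theta$ small this interval is empty with probability $O(n^{-1-c})$. A union bound over $E\in J\cap n^{-1}\mathbb Z$ gives $\gap_J(H)\le2r+2/n$ with probability $1-o(1)$.

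{\it Step 3: the cost at a typical energy.} Suppose $\min_J\gamma<1$. Choose a bulk interval $J'$ in the interior of $J$ on which $\gamma\le1-2c_1$, with $c_1>0$. Let $E$ be uniform on $J'$ and independent of everything else. We claim that for any fixed integrable function $f$ on $\R$ with values in a separable Hilbert space,
\begin{equation}\label{lln}
\frac1{nr}\sum_if(x_i/r)-\rho(E)\int f\longrightarrow0\qquad\text{in probability}.
\end{equation}
For step functions this is (L2). The general case follows by $L^1$ approximation, because the integral of $\frac1{nr}\sum_i\|f((\lambda_i-E)/r)\|$ over $E\in\R$ equals $\|f\|_{L^1}$.

In units where $r=1$, the flow depends only on $R$. In these units let $f(x)$ be the function $\tau\mapsto b(T_\tau x)$, viewed as an element of $L^2[0,\tau_1]$. Then $f$ is odd, and
$$\|f(x)\|^2=\int_x^{Tx}b\le\min\big(\log(Tx/x),\,b(x)^2\big).$$
So $f$ is integrable with integral zero. Returning to the original units, \eqref{lln} gives $\int_0^{\tau_1}B_\tau^2\,d\tau=o(r^2)$ in probability. The function $|\log T'|$ is also integrable: it has a logarithmic singularity at $0$ and is $O(x^{-4})$ at infinity. Hence $\sum_i|\log T'(x_i)|=O(nr)=o(\log n)$ with probability $1-o(1)$. By \eqref{Llow}, for $\theta$ small we have $\CL\ge n^{-1+c_1}$ with probability $1-o(1)$.

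{\it Step 4: the lower bound.} We now write $T^E$ and $\CL^E$ to show the dependence on $E$. Fix $0<\eps<1$, and let
$$\CA:=\{\gap_J(H)<2(1-\eps)r\},\qquad\CA_E:=\CA\cap\{\CL^E\ge n^{-1+c_1}\}.$$
Let $E,E'\in J'$ with $|E-E'|\ge(1+1/\eps)r$. A configuration in $\CA$ has an eigenvalue within $(1-\eps)r$ of $E'$. By \eqref{move}, $T^E$ moves it by at most $\eps r$, so the image configuration is not in the range of $T^{E'}$. Thus $T^E\CA_E$ and $T^{E'}\CA_{E'}$ are disjoint. Using Fubini's theorem, \eqref{cov} and Step 3,
$$(1+1/\eps)\,r\ge\int_{J'}\P(T^E\CA_E)\,dE\ge n^{-1+c_1}\int_{J'}\P(\CA_E)\,dE=n^{-1+c_1}\big(|J'|\,\P(\CA)-o(1)\big).$$
Hence $\P(\CA)=o(1)$. As $a$ and $\eps$ were arbitrary, Steps 2 and 4 prove the proposition.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:gap}}\label{sec:comp}

\subsection{Removing the gaussian component}

Let $M_n$ be a Wigner matrix and $L:=n^{1/10}$. Regard an entry $\xi$ above the diagonal as a vector in $\R^\beta$, and let $\mu$ and $\Sigma$ be its mean and covariance given $|\xi|\le L$. By Definition \ref{def}, $\mu=o(1)$ and $\Sigma\succeq c\,\mathrm{Id}$. Put
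$$\hat\xi:=\begin{cases}\mu+(\mathrm{Id}-\frac t\beta\Sigma^{-1})^{1/2}(\xi-\mu),&|\xi|\le L,\\ \xi,&|\xi|>L,\end{cases}$$
and put $\hat\xi:=\xi$ on the diagonal. Then $\E\hat\xi=0$ and $\hat\xi=\xi+O(t(1+|\xi|))$, so $V:=(\hat\xi_{ij}/\sqrt n)$ is admissible.

Define $H$ by \eqref{H}. The entries of $\sqrt nH$ are $\xi'=\hat\xi+\sqrt t\,g$, with $g$ gaussian. Off the diagonal, given $|\xi|\le L$, the variables $\xi$ and $\xi'$ have the same mean and covariance. Their mixed moments of order $k=3,4$ differ by $O(tL^{k-2})$, and their fifth absolute moments are $O(L^3)$.

\begin{lemma}[Comparison]\label{lem:comp}
Fix $D>0$ and a real $f\in C_c^\infty(\R)$. Let $\mathcal N\subset J$ be a nonempty set of at most $n^2$ points. For a Hermitian matrix $X$, put
$$S_E(X):=\tr f\Big(\frac{X-E}{h_n}\Big),\qquad\Lambda(X):=\max_{E\in\mathcal N}S_E(X).$$
Then for $\sigma=\pm1$, $x\in\R$ and $1\le y\le\sqrt{\log n}$,
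$$\P(\sigma\Lambda(W_n)\ge x+y)\le3\max\Big(\P(\sigma\Lambda(H)>x),\ e^{-Dy\sqrt{\log n}}\Big).$$
\end{lemma}

\begin{proof}
Denote the maximum on the right by $e^{-\kappa}$. The function
$$\tilde\Lambda:=\frac1{\log^2n}\log\sum_{E\in\mathcal N}\exp(S_E\log^2n)$$
differs from $\Lambda$ by $o(1)$. Fix a smooth $\chi:\R\to[0,1]$ equal to $0$ on $(-\infty,1/3]$ and to $1$ on $[2/3,\infty)$. Put $\Phi:=\exp(\kappa\chi((\sigma\tilde\Lambda-x)/y))$. Then $1\le\Phi\le n^D$ and $\E\Phi(H)\le2$. By Markov's inequality it suffices to prove
\begin{equation}\label{Phi}
\E\Phi(W_n)=(1+o(1))\,\E\Phi(H).
\end{equation}

We need two properties of $\Phi$. First, an arbitrary change of one entry and its conjugate changes every $S_E$ by $O(1)$. Since $\kappa/y\le D\sqrt{\log n}$, it changes $\Phi$ by a factor $n^{o(1)}$.

Second, call $X$ \emph{good} if $\max_{i,j}|G_{ij}(E+\ii\eta_*)|\le C$ for all $E$ in a fixed neighbourhood of $J$. By the resolvent identity this persists, with $2C$ for $C$, if one entry changes by at most $n^{-1/3}$. The function $\eta\Im G_{ii}$ is nondecreasing in $\eta$. For a good matrix and $0<\eta\le\eta_*$ this gives $|(G^2)_{ij}|\le C\eta_*/\eta^2$, and integration gives $|G_{ij}|\le C\eta_*/\eta$. So derivatives of $\tr G$ of order $1\le k\le5$ in one entry are $O(\eta_*^k/\eta^{k+1})$.

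By the Helffer--Sj\"ostrand formula, $S_E=\frac1\pi\int_\C\bar\partial\tilde f(z)\tr G(z)\,d^2z$. Here $\tilde f$ is an almost analytic extension of $f((\cdot-E)/h_n)$, supported within $O(h_n)$ of $E$, with $|\bar\partial\tilde f|\le Ch_n^{-7}|\Im z|^6$. Thus the derivatives of $S_E$ of order $k$ are $O((\eta_*/h_n)^k)$. By the chain rule, the derivatives of $\Phi$ of order at most $5$ in one entry are at most $n^{o(1)}\Phi$ at good matrices. At arbitrary matrices, the same argument with $\|G\|\le1/\eta$ bounds them by $n^{O(1)}$.

Now replace the entries $\xi$ by $\xi'$ one at a time. Let $X,X'$ be two consecutive matrices, and let $X^0$ have a zero in the position being changed. All the intermediate matrices are uniformly admissible, so $X$ is good w.o.p. by Proposition \ref{prop:meso}. So is $X^0$, because it is independent of $\xi$ and $\P(|\xi|\le L)\ge1/2$. Also $|g|\le L$ w.o.p. By the polynomial bounds above, the exceptional events contribute $O(n^{-10})$ to the expansions below. This is negligible, as $\Phi\ge1$.

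Consider an off-diagonal position. On $\{|\xi|\le L\}$, expand $\Phi(X)$ and $\Phi(X')$ around $X^0$ to fourth order. The contribution to $|\E\Phi(X')-\E\Phi(X)|$ is at most
$$n^{o(1)}\big(n^{-3/2}tL+n^{-2}tL^2+n^{-5/2}L^3\big)\E\Phi(X^0)\le n^{-2.2+o(1)}\,\E\Phi(X^0).$$
On $\{|\xi|>L\}$ we have $\xi'=\xi+\sqrt t\,g$, and we expand around $X$ to first order. The linear term has mean zero, and $\Phi(X)\le n^{o(1)}\Phi(X^0)$. The contribution is therefore at most
$$n^{o(1)}\frac tn\,\P(|\xi|>L)\,\E\Phi(X^0)\le n^{-2.1+o(1)}\,\E\Phi(X^0).$$
For a diagonal position, the latter expansion gives $n^{-1.9+o(1)}\E\Phi(X^0)$. Finally, $\E\Phi(X^0)\le n^{o(1)}\E\Phi(X)$. The relative errors of all the replacements thus add up to $n^{-0.1+o(1)}$, which proves \eqref{Phi}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(i)}

Let $0<\delta<1/2$. By (L1) there is $a\ge1$ such that, with probability at least $1-n^{-D-2}$, $H$ satisfies \eqref{LSCL} for all intervals near $J$ of length at least $ah_n$. Choose smooth unimodal functions $f_\pm$ with
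$$\one_{[\delta a,(2-\delta)a]}\le f_-\le\one_{(0,2a)},\qquad\one_{[0,2a]}\le f_+\le\one_{[-\delta a,(2+\delta)a]}.$$
Their superlevel sets at heights in $(0,1)$ are intervals of length at least $a$. On the above event, for $f=f_\pm$ and $E\in J$, we therefore have
$$S_E(H)=2a\sqrt{\log n}\,\big(\rho(E)+O(\delta)\big).$$
Apply Lemma \ref{lem:comp} with $\mathcal N=\{E\}$, both signs $\sigma$, $y=\delta\sqrt{\log n}$, and $(D+2)/\delta$ in place of $D$. The same estimate then holds for $W_n$ with probability $1-O(n^{-D-2})$. Cover $J$ by consecutive intervals of length $2ah_n$. With probability at least $1-n^{-D}$, all of them satisfy \eqref{LSCL} with $O(\delta)$ in place of $\delta$. By approximation from inside and outside, so does every $I\subset J$ of length at least $ah_n/\delta$. Rescaling $\delta$ completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:gap}}

Let $g_*$ be the limit in \eqref{gaplimit}, and let $0<b<b'$. Choose a smooth $f$ with $-\one_{(-b',b')}\le f\le-\one_{[-b,b]}$. Let $\mathcal N$ be the set of $E\in n^{-1}\mathbb Z$ with $[E-b'h_n,E+b'h_n]\subset J$. For any $X$,
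$$\gap_J(X)>2b'h_n+2/n\ \Longrightarrow\ \Lambda(X)=0,\qquad\gap_J(X)<2bh_n\ \Longrightarrow\ \Lambda(X)\le-1 .$$
All statements in the rest of this proof hold with probability $1-o(1)$.

If $2b'<g_*$, then $\Lambda(H)=0$ by Proposition \ref{prop:gap}. Lemma \ref{lem:comp} with $(\sigma,x,y)=(-1,0,1)$ gives $\Lambda(W_n)>-1$, so $\gap_J(W_n)\ge2bh_n$.

If $2b>g_*$, then $\Lambda(H)\le-1$. The lemma with $(\sigma,x,y)=(1,-1,1)$ gives $\Lambda(W_n)<0$, so $\gap_J(W_n)\le2b'h_n+2/n$. Now let $b$ and $b'$ tend to $g_*/2$. \qed

\subsection{Proof of Theorem \ref{thm:main}(ii)}

By Theorem \ref{thm:gap}, with probability $1-o(1)$ the left half of $J$ contains an empty interval $I_0$ of length $h_n$. Let $I$ be the adjacent interval of length $Ch_n$ on its right. Then $N_I=N_{I_0\cup I}$. If both $I$ and $I_0\cup I$ satisfy \eqref{LSCL}, then $\min_J\rho\le\delta(2C+1)$. This is false for small $\delta$. \qed

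\section{The infinity norm of eigenvectors}\label{sec:vec}

We prove Theorem \ref{thm:vec}. Let $\eta:=A\log n/n$ with $A$ a large constant. Let $z=E+\ii\eta$, where $E$ runs over an $\eta$-net of $J$ with at most $n$ points. By Theorem \ref{thm:main}(i), with probability at least $1-n^{-D-1}$ all these points satisfy
$$\Im s(z)\ge\frac{N_{[E-\eta,E+\eta]}}{2n\eta}\ge c_0:=\frac12\min_J\rho .$$
Then $\Im s^{\{i\}}(z)\ge c_0/2$ for all $i$.

Apply Lemma \ref{lem:proj}, conditionally on the minor, with $p=1$ and $B=\eta\Im G^{\{i\}}$. By \eqref{schur}, the probability that $\Im s^{\{i\}}\ge c_0/2$ and $|G_{ii}|>128/c_0$ is at most $n^{-cc_0A/2}$. For $A$ large, a union bound shows that with probability at least $1-n^{-D}$ we have $|G_{ii}(z)|\le128/c_0$ for all $i$ and all $z$ in the net. If $u$ is a unit eigenvector with eigenvalue within $\eta$ of $E$, the spectral theorem gives
$$|u(i)|^2\le2\eta\Im G_{ii}(z)\le\frac{256A\log n}{c_0n}.$$
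This proves the theorem. \qed

\appendix
\section{Proof of Theorem \ref{thm:tail}}

We build the matrix one row and column at a time, and follow the trace of the resolvent along a curve on which it is almost conserved. The notation is independent of Sections \ref{sec:gauss} and \ref{sec:comp}.

The only probabilistic input is Adamczak's inequality \cite[Theorem 2.3]{Ad}, which removes the logarithmic factors from the quadratic form estimate of \cite{VW}. Identify $\C^j$ with $\R^{2j}$, and let $\zeta_j:=\xi_{j+1,j+1}$. For any complex $j\times j$ matrix $A$ and $b\in\C$, that inequality and the tail bound for $\zeta_j$ give
\begin{equation}\label{HW}
\P\big(|X_j^*AX_j-\tr A+b\zeta_j|\ge x\big)\le C\exp\Big(-\frac c{K^2}\min\Big\{\frac{x^2}{\|A\|_F^2+|b|^2},\frac x{\|A\|}\Big\}\Big).
\end{equation}

\subsection{Characteristics of the minor process}

Let $M_j$ be the upper left $j\times j$ corner of $M_n$, and put
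$$F_j(z):=z+\tr(M_j-z)^{-1},\qquad f_j(z):=z+\sqrt j\,m(z/\sqrt j),\qquad F_0(z):=f_0(z):=z .$$
Differentiating the logarithm of Schur's determinant formula gives
\begin{equation}\label{rec}
F_{j+1}=F_j-\tilde F_j'/\tilde F_j,\qquad\tilde F_j(z):=z-\zeta_j+X_j^*(M_j-z)^{-1}X_j .
\end{equation}
All these functions map $\C^+$ to itself, so they satisfy
\begin{equation}\label{pick}
|F'(z)|\le\Im F(z)/\Im z .
\end{equation}
The inverse of $f_j$ is $w\mapsto w+j/w$, defined on $\Omega_j:=\{w\in\C^+:|w|^2>j\}$. Fix $w\in\C^+$, and put $v:=\Im w$ and $R:=|w|^2$. For $j<R$ define
$$d_j:=R-j,\quad z_j:=w+\frac jw,\quad\eta_j:=\Im z_j=\frac{vd_j}R,\quad\ell_j:=v\eta_j,\quad Y_j:=\eta_j\big(F_j(z_j)-w\big).$$
Then $\ell_j\le d_j$, $Y_0=0$ and $|Y_j|\le2n$. If $z_n=\sqrt n\,z$, then $Y_n=n\Im z\,(s(z)-m(z))$, which is the quantity we want to bound. From $f_j'(z_j)=w^2/(w^2-j)$ we get
\begin{equation}\label{fprime}
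|f_j'(z_j)|=\frac R{\sqrt{d_j^2+4jv^2}},\qquad\Re f_j'(z_j)=\frac{Rd_j+2jv^2}{d_j^2+4jv^2}.
\end{equation}

Fix $\ell\ge C_1K^2$, with $C_1$ large. Call $j\le n$ \emph{active} if $\ell_j\ge\ell$. The active indices form an initial segment. For active $j$ put
$$e_j:=(\ell/\ell_j)^{1/16},\qquad\kappa_j:=\min(1,v|w|/d_j),\qquad\sigma_j:=\kappa_j+e_j,\qquad\chi_j:=\one_{d_j\le v|w|/2}.$$
Note that $\kappa_j\ge v/|w|$. Call $j$ \emph{regular} if
\begin{align}
|F_j(z_j)-w|&\le\tfrac12e_j^8\,v,\label{A1}\\
|F_j'(z_j)-f_j'(z_j)|&\le C_0\,e_j^2\,v/\eta_j,\label{A2}
\end{align}
where $C_0$ is an absolute constant fixed below. Finally, let $\varphi(y):=\int_0^1\exp(\Re(e^{2\pi\ii\theta}y))\,d\theta$. This is an increasing function of $|y|$, and $\varphi(y)\ge\frac13e^{|y|/2}$.

\begin{lemma}[One step]\label{lem:step}
Let $a_j:=\exp((Ce_j^2-\frac23\chi_j)/d_j)$, with $C$ large. If $j+1$ is active and $j$ is regular, then for $0\le\lambda\le c\ell_{j+1}/K^2$,
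$$\E\big(\varphi(\lambda Y_{j+1})\mid M_j\big)\le\varphi(\lambda a_jY_j)\exp\big(CK^2(\lambda+\lambda^2)\sigma_j/d_j\big).$$
\end{lemma}

\begin{proof}
We drop the index $j$ from $F,\tilde F,d,e,\kappa,\sigma,\chi$, and write $\eta:=\eta_{j+1}=(1-1/d)\eta_j$. Let $S_k:=\tr|M_j-z_j|^{-k}$. Recall that $v/\eta_j=R/d$. By regularity and \eqref{fprime},
$$1+S_2=\frac{\Im F(z_j)}{\eta_j}\le\frac{Cv}\eta,\qquad2\eta_j^2S_4=\frac{\Im F(z_j)}{\eta_j}-\Re F'(z_j)\le\frac{C\sigma^2v}\eta .$$
By the Cauchy--Schwarz inequality, $S_3\le C\sigma v/\eta^2$. The segment from $z_j$ to $z_{j+1}$ has length $1/|w|\le\eta_j/\ell_j$. On this segment we therefore have
$$|F'|\le Cv/\eta,\qquad|F''|\le C\sigma v/\eta^2,\qquad|F|\ge|w|/4 .$$
Let $U:=\eta\,(\tilde F'/\tilde F-F'/F)(z_{j+1})$. Evaluate \eqref{rec} at $z_{j+1}$, and expand $F$ and $F'/F$ around $z_j$. After multiplication by $\eta$, the errors are $O(\sigma v/\eta R+v^2/\eta|w|^3)=O(\sigma/d)$. Thus
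\begin{equation}\label{Yrec}
Y_{j+1}=\Big(1-\frac1d\Big)\Big(1+\frac{F'(z_j)}{wF(z_j)}\Big)Y_j-U+O(\sigma/d).
\end{equation}
If $\chi=1$, then $j\ge R/2$ and $4jv^2\ge8d^2$. So \eqref{fprime} gives $|f_j'(z_j)|\le(1-\frac23\chi)R/d$ in all cases. By regularity, the coefficient of $Y_j$ in \eqref{Yrec} has modulus at most $a_j$.

It remains to estimate $U$, conditionally on $M_j$. With all functions evaluated at $z_{j+1}$, we have $U(1+\gamma)=\alpha$, where
$$\gamma:=\frac{\tilde F-F}F,\qquad\alpha:=\frac{\eta(\tilde F'-F')}F-\frac{\eta F'}F\,\gamma .$$
Both $\gamma$ and $\alpha$ have the form appearing in \eqref{HW}. Put $q:=\eta|w|$, so that $\ell_{j+1}\le q\le d$ and $q^2=d_{j+1}\ell_{j+1}$. Note that $|\eta F'/F|\le Cv/|w|\le C\kappa$. In both cases $\|A\|\le C/q$. The quantity $\|A\|_F^2+|b|^2$ is $O(1/d)$ for $\gamma$, and $O(\sigma^2/d)$ for $\alpha$.

By \eqref{pick}, $|U|\le2$. Also $|U|\le2|\alpha|$ unless $|\gamma|>1/2$, which has probability at most $Ce^{-cq/K^2}$. With $\omega^2:=K^2\sigma^2/d$, it follows that
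$$\P(|U|\ge x)\le C\exp\big(-c\min(x^2/\omega^2,\ xq/K^2)\big).$$
Moreover $K^4/q^2\le C\omega^2$, because $K^2/\ell_j\le e^{16}\le\sigma^2$. Integrating the tail gives
$$\E|U|^2\exp(\lambda|U|)\le C\omega^2\exp(C\lambda^2\omega^2)\qquad\text{for }0\le\lambda\le cq/K^2 .$$
Similarly $\E|\gamma|^2\le CK^2/d$. Since $\E\alpha=0$, we get $|\E U|=|\E U\gamma|\le CK^2\sigma/d$. By Taylor's formula, for every complex $\vartheta$ of modulus $1$,
$$\E\exp(\lambda\Re(\vartheta U))\le\exp\big(CK^2(\lambda+\lambda^2)\sigma/d\big).$$
Insert this in \eqref{Yrec} and average over $\vartheta$.
\end{proof}

\begin{lemma}[Maximal inequality]\label{lem:max}
Let $N$ be active and $CK^2\le u\le\ell_N$. The probability that some $j\le N$ with $d_j\le2d_N$ has $|Y_j|\ge u$, while all indices before $j$ are regular, is at most $3\exp(-cu^2/K^2)$.
\end{lemma}

\begin{proof}
Let $\pi_j:=\prod_{j\le i<N}a_i$. Since $e_j\le(d_N/d_j)^{1/16}$, we have $\sum_{j<N}e_j/d_j\le C$. Hence $\pi_j\le C$ always, $\pi_j\ge c$ if $d_j\le2d_N$, and $\pi_{j+1}\le C(d_N/d_j)^{2/3}$ if $\chi_j=1$. Also $\sum_{\chi_j=0}\kappa_j/d_j\le C$. Combining these bounds gives
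$$\sum_{j<N}\pi_{j+1}\sigma_j/d_j\le C .$$
Let $\lambda\le c\ell_N/K^2$. By Lemma \ref{lem:step}, the process
$$\varphi(\lambda\pi_jY_j)\exp\Big(-CK^2(\lambda+\lambda^2)\sum_{i<j}\frac{\pi_{i+1}\sigma_i}{d_i}\Big)\one\{\text{all }i<j\text{ are regular}\},\qquad j\le N,$$
is a nonnegative supermartingale starting at $1$. By the maximal inequality for such processes, the probability in question is at most $3\exp(-c\lambda u+CK^2(\lambda+\lambda^2))$. Take $\lambda$ to be a small multiple of $u/K^2$.
\end{proof}

\subsection{Induction on the scale}

Let $P(\ell)$ be the supremum over $w\in\C^+$ of the probability that \eqref{A1} fails at some active index. Condition \eqref{A1} says that $|Y_j|\le\frac12\sqrt{\ell\ell_j}$, so $P(\ell)=0$ for $\ell\ge4n$. We derive \eqref{A2} from \eqref{A1} on nearby curves, with larger values of $\ell$.

Fix $w$. For $k\ge0$, let block $k$ consist of the $j\le n$ with $2^k\ell\le\ell_j<2^{k+1}\ell$. In block $0$, \eqref{A1} implies \eqref{A2} by \eqref{pick}. For a nonempty block $k\ge1$ with last index $N$, put
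$$r:=\tfrac14\min(v,d_N/|w|),\qquad w_k:=w+2^{-k/8}r\,w/|w| .$$
Let $\mathcal G$ be the event that, for every such $k$, condition \eqref{A1} for the pair $(w_k,2^{k/2}\ell)$ holds at all indices active for that pair. Then $\P(\mathcal G^c)\le\sum_{k\ge1}P(2^{k/2}\ell)$.

Suppose that $\mathcal G$ holds and that \eqref{A1} holds at some $j$ in block $k\ge1$. The open disc of radius $2r$ around $w$ lies in $\Omega_j$. The function $\Psi(w'):=F_j(w'+j/w')$ maps this disc into $\C^+$, and $\Im\Psi(w)\le3v/2$. By Carath\'eodory's inequality, its Taylor coefficient of order $p\ge1$ at $w$ is at most $3v/(2r)^p$ in modulus.

The value of $\ell_j$ increases when $w$ moves radially outwards. So $j$ is active for $(w_k,2^{k/2}\ell)$, and both $|\Psi(w)-w|$ and $|\Psi(w_k)-w_k|$ are at most $2^{-k/4}v$. Taylor's formula now gives
$$|\Psi'(w)-1|\le C2^{-k/8}v/r .$$
We have $F_j'(z_j)-f_j'(z_j)=(\Psi'(w)-1)f_j'(z_j)$. By \eqref{fprime}, $|f_j'(z_j)|\le CR/\max(d_j,v|w|)\le Cr/\eta_j$. This proves \eqref{A2} with an absolute constant $C_0$.

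On $\mathcal G$, all indices before the first failure of \eqref{A1} are therefore regular. Apply Lemma \ref{lem:max} to each block $k\ge0$, with $u=2^{k/2-1}\ell$, and sum over $k$. We obtain
$$P(\ell)\le C_2\exp(-c_2\ell^2/K^2)+\sum_{k\ge1}P(2^{k/2}\ell).$$
If $C_1$ is large, downward induction on $\ell$ gives $P(\ell)\le2C_2\exp(-c_2\ell^2/K^2)$ for all $\ell\ge C_1K^2$. Consequently all active indices are regular, except with probability $C\exp(-c\ell^2/K^2)$.

\subsection{Conclusion of the proof}

Let $z=E+\ii\eta\in\C^+$ and $u\ge C_1K^2$. After rescaling, \eqref{tail1} is a bound on the probability that $\eta|F_n(z)-f_n(z)|\ge u$. Take $w=f_n(z)$, so that $z_n=z$ and $\ell_n=\eta\Im f_n(z)$. If $u\le\ell_n$, the bound follows from the previous paragraph with $\ell=\ell_n$, and Lemma \ref{lem:max} with $N=n$.

If $u>\ell_n$, choose $z'=E+\ii\eta'$ with $\eta'>\eta$ and $\eta'\Im f_n(z')=u$. By \eqref{pick}, for real $a$ and $F=F_n$ or $f_n$, the function $y\mapsto y|F(E+\ii y)-a|$ is nondecreasing. With $a=\Re f_n(z')$ this gives
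$$\eta|F_n(z)-f_n(z)|\le\eta'|F_n(z')-f_n(z')|+2u .$$
The first case applies at $z'$. This proves \eqref{tail1}, after adjusting the constants.

Finally, \eqref{tail1} implies $\|s(z)-m(z)\|_{L^p}\le C(K^2+K\sqrt p)/(n\Im z)$ for $p\ge1$. Apply Lemma \ref{lem:pl}, with $\eta$ a small multiple of $\delta|I|$, and Minkowski's inequality. We get
$$\Big\|N_I-n\int_I\rho\Big\|_{L^p}\le\frac{C(K^2+K\sqrt p)}\delta+\frac{\delta n|I|}{10}.$$
Markov's inequality with $p=c\,\delta^4n^2|I|^2/K^2$ gives \eqref{tail2}. \qed

\end{document}
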